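\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[Thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}

\begin{document}

\title[Roots of polynomial congruences]{Equidistribution of roots of polynomial congruences to almost prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an irreducible polynomial of degree at least two and let $k\geq 3$ be fixed. We prove that the fractions $\nu/n$ with $f(\nu)\equiv 0 \pmod n$ are equidistributed modulo one when $n$ runs over the products of $k$ distinct primes. For unrestricted moduli, we bound the discrepancy by $(\log X)^{-1+o(1)}$ in every degree. This goes beyond results of C.~Hooley and of E.~Kowalski and K.~Soundararajan. As an application, we show that equidistribution persists when a single root is selected, in an arbitrary way, modulo each prime.
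\end{abstract}

\maketitle

\section{Introduction}

This article deals with the distribution modulo one of the fractions $\nu/n$, where $\nu$ is a root modulo $n$ of a fixed irreducible polynomial $f\in\ZZ[T]$ of degree $d\geq 2$. These fractions govern the error terms met when one sieves the values of $f$, counts their divisors or looks for their large prime factors.

The central conjecture of the subject predicts that they are equidistributed when $n$ runs over the primes. The quadratic case is well understood. C.~Hooley \cite{Hooley63} obtained a power saving for the Weyl sums of $T^2+a$ over all moduli. The conjecture itself was proved by W.~Duke, J.~Friedlander and H.~Iwaniec \cite{DFI} for negative discriminants and by \'A.~T\'oth \cite{Toth} for positive ones. These works start from the correspondence between roots and binary quadratic forms. There are parametrizations of the roots in higher degree, see for example \cite{HB} and \cite{Welsh}, but they have not led to comparable results.

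For arbitrary $d$, Hooley \cite{Hooley64} proved equidistribution when $n$ runs over all integers. More precisely, for a fixed integer $h\neq0$, he showed that
\begin{equation}\label{eq:hooley}
\sum_{n\leq X}\ \sum_{f(\nu)\equiv 0\ (n)}e^{2\pi ih\nu/n}\ll \frac{X}{(\log X)^{\delta_d+o(1)}},\qquad \delta_d=\frac{d-\sqrt d}{d!}.
\end{equation}
Much later, E.~Kowalski and K.~Soundararajan \cite{KS} recognized this theorem as a general property of the Chinese remainder theorem. Motivated by a conjecture of E.~Hrushovski \cite{Hrushovski} on prime moduli, they also treated the points
\begin{equation}\label{eq:points}
\mathbf v(n,\nu)=\left(\frac{\nu}{n},\frac{\nu^2}{n},\dots,\frac{\nu^{d-1}}{n}\right)\in\TT^{d-1}=(\RR/\ZZ)^{d-1},
\end{equation}
for which they obtained the discrepancy bound $(\log X)^{-1/(4d\cdot d!)}$. Moreover, they proved equidistribution for moduli with $k$ prime factors, provided that $k$ tends to infinity (not too quickly) with $X$.

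In both \cite{Hooley64} and \cite{KS}, the cancellation takes place among the roots attached to one modulus. It therefore requires moduli with many roots, and so with many prime factors. To our knowledge, for $d\geq3$ the problem of equidistribution for moduli with a fixed number $k$ of prime factors was open for every value of $k$.
\bigskip

Our purpose is to solve this problem for all $k\geq 3$, in every degree and for the points \eqref{eq:points}. We do not reach $k=1$ or $k=2$; in particular the conjecture on prime moduli remains open. The same method replaces the exponent $\delta_d$ in \eqref{eq:hooley} by $1$, which bounds the sum over all moduli, up to a power of $\log\log X$, by the number of terms with prime modulus. The cancellation is now found between different moduli, and it comes from the idea behind the larger sieve of P.~X.~Gallagher \cite{Gallagher}. In particular, it is still present when each modulus has only one root.

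\section{Notation and statement of the results}

We fix a polynomial $f$ of degree $d\geq 2$ which is irreducible in $\ZZ[T]$. We write $e(t)=e^{2\pi it}$, $\log_2X=\log\log X$ and $\log_3X=\log\log_2X$. The letters $p,q,r,m$ always denote primes. The number $X$ is large and, unless otherwise stated, implied constants depend only on $f$ and $k$.

Let $Z(n)\subset\ZZ/n\ZZ$ be the set of roots of $f$ modulo $n$ and let $\rho(n)=|Z(n)|$. We will use the following classical facts.
\begin{itemize}
\item The function $\rho$ is multiplicative, $\rho(p)\leq d$ and $\rho(p^\alpha)\ll1$ (see \cite[Chapter III]{Nagell}). In particular $\rho(n)\ll_\varepsilon n^\varepsilon$.
\item We have $\sum_{n\leq X}\rho(n)\asymp X$ (see \cite{Hooley64}).
\item By the prime ideal theorem, there is a constant $c_f$ such that
\begin{equation}\label{eq:pit}
\sum_{p\leq t}\rho(p)\sim\frac{t}{\log t},\qquad \sum_{p\leq t}\frac{\rho(p)}{p}=\log_2t+c_f+o(1).
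\end{equation}
\end{itemize}
For a set $\cN$ of positive integers, consider the points $\mathbf v(n,\nu)$ with $n\in\cN$, $n\leq X$ and $\nu\in Z(n)$. We denote by $\cD(\cN,X)$ their discrepancy, that is the supremum, over all boxes of $\TT^{d-1}$, of the absolute difference between the proportion of points in the box and its volume. Let $\cN_k$ be the set of products of $k$ distinct primes. Our main result is the following.

\begin{Thm}\label{Thm:almost-primes}
Let $k\geq3$. The points $\mathbf v(n,\nu)$, with $n\in\cN_k$ and $\nu\in Z(n)$, are equidistributed in $\TT^{d-1}$. More precisely,
\[
\cD(\cN_k,X)\ll\frac{(\log_3X)^d}{\log_2X}.
\]
\end{Thm}

Looking at the first coordinate, we get the equidistribution of the fractions $\nu/n$. For unrestricted moduli we have a much faster rate.

\begin{Thm}\label{Thm:all-moduli}
We have
\[
\cD(\NN,X)\ll\frac{(\log_2X)^{d+3}}{\log X}.
\]
\end{Thm}

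Both theorems come from estimates for Weyl sums, in which we can insert weights at no cost. Let
\[
g(T)=h_1T+\dots+h_{d-1}T^{d-1}\in\ZZ[T],\qquad 0<\max_i|h_i|\leq X.
\]
For every prime power $p^\alpha$, let $\kappa_{p^\alpha}$ be a complex function on $Z(p^\alpha)$ of modulus at most $1$. We define
\[
\kappa(n,\nu)=\prod_{p^\alpha\| n}\kappa_{p^\alpha}(\nu),\qquad
W(n)=\sum_{\nu\in Z(n)}\kappa(n,\nu)\,e\left(\frac{g(\nu)}{n}\right).
\]
{\bf All the estimates below are uniform in $g$ and $\kappa$.}

\begin{Thm}\label{Thm:weyl}
The following estimates hold.
\begin{enumerate}
\item[$\mathrm{(i)}$] For $k\geq3$,
\[
\sum_{n\leq X,\ n\in\cN_k}W(n)\ll\frac{X(\log_2X)^{k-2}\log_3X}{\log X}.
\]
\item[$\mathrm{(ii)}$] For unrestricted moduli,
\[
\sum_{n\leq X}W(n)\ll\frac{X(\log_2X)^4}{\log X}.
\]
\end{enumerate}
\end{Thm}

We will see in Section~\ref{sec:examples} that, in this generality, $\mathrm{(ii)}$ is optimal up to the power of $\log_2X$.

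A typical $n\in\cN_3$ has two prime factors of size $n^{o(1)}$. Our last result concerns moduli whose three prime factors all exceed a fixed power of $n$.

\begin{Thm}\label{Thm:large-factors}
Let $0<\eta\leq1/100$. If $X$ is large enough in terms of $f$ and $\eta$, then
\[
\sum_{X^{\eta/2}<r\leq X^\eta}\ \sum_{X^{1/8}<m\leq X^{1/4}}\ \sum_{X^{1/2}<p\leq X}\frac{W(rmp)}{rmp}\ll\eta^{1/4}.
\]
\end{Thm}

\begin{Cor}\label{Cor:large-factors}
Let $\Omega$ be a non-empty open subset of $\TT^{d-1}$. There exists $c>0$ such that infinitely many $n\in\cN_3$ have no prime factor below $n^c$ and have a root $\nu\in Z(n)$ with $\mathbf v(n,\nu)\in\Omega$.
\end{Cor}

In Section~\ref{sec:inequality} we prove a general inequality for sums of reciprocal phases. It is applied to the sums $W(n)$ in Section~\ref{sec:blocks}. Section~\ref{sec:almost-primes} contains the proofs of Theorem~\ref{Thm:weyl}\,(i) and Theorem~\ref{Thm:almost-primes}, and Section~\ref{sec:all-moduli} those of Theorem~\ref{Thm:weyl}\,(ii) and Theorem~\ref{Thm:all-moduli}. Theorem~\ref{Thm:large-factors} and its corollary are proved in Section~\ref{sec:examples}, where we also give some examples.

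\section{An inequality for reciprocal phases}\label{sec:inequality}

For a finite set $\cS$ of positive integers and an integer $j\geq1$, let $E_j(\cS)$ be the number of solutions of
\begin{equation}\label{eq:reciprocals}
\frac1{s_1}+\dots+\frac1{s_j}=\frac1{s_{j+1}}+\dots+\frac1{s_{2j}},\qquad s_1,\dots,s_{2j}\in\cS.
\end{equation}
This equation was used by A.~A.~Karatsuba \cite{Karatsuba} in the study of short Kloosterman sums. In the next lemma we combine it with Gallagher's count of congruent pairs \cite{Gallagher}, performed inside each residue class modulo a common multiple of the elements of $\cS$. The high moment plays the same role as in the proof of Chang's lemma on large Fourier coefficients \cite{Chang}.

\begin{Lem}\label{Lem:key}
Let $j\geq1$. Let $\cS$ be a finite set of positive integers with largest element $S$, and let $L\geq1$ be a common multiple of its elements. Let $\cM$ be a finite set of primes larger than $2jS^{2j-1}$ and let $(y_i)_{i\in I}$ be a finite family of integers. Let $\Delta,\Lambda,V,Y$ be positive numbers such that:
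\begin{enumerate}
\item for each $i\in I$, there are at most $\Lambda$ indices $i'\in I$ for which $y_i-y_{i'}$ is divisible by more than $\Delta$ primes of $\cM$;
\item $\sum_{m\in\cM}1/m\leq V$ and $\max(|I|,\Lambda L|\cM|)\leq Y$.
\end{enumerate}
Then, for all complex numbers $w_s$ with $|w_s|\leq1$, we have
\[
\sum_{m\in\cM}\frac1m\sum_{i\in I}\max_t\Bigg|\sum_{\substack{s\in\cS\\ s\leq t}}w_s\,e\left(\frac{y_i}{sm}\right)\Bigg|
\leq VY\left(\frac{(1+\Delta)\,|\cS|\,E_j(\cS)}{V}\right)^{\frac1{2j}}.
\]
\end{Lem}

\begin{proof}
Any $m\in\cM$ is coprime to any $s\in\cS$, because $m>S$. Let $\bar s$ be the inverse of $s$ modulo $m$ and $\bar m$ the inverse of $m$ modulo $s$, so that
\[
\frac{1}{sm}\equiv\frac{\bar m}{s}+\frac{\bar s}{m}\pmod 1.
\]
If $y_i\equiv b\pmod L$ and $y_i\equiv c\pmod m$, the maximum in the statement is therefore equal to
\[
\Phi_m(b,c)=\max_t\Bigg|\sum_{\substack{s\in\cS\\ s\leq t}}w_s\,e\left(\frac{b\bar m}{s}\right)e\left(\frac{c\bar s}{m}\right)\Bigg|.
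\]
Let $N_m(b,c)$ be the number of $i\in I$ satisfying these two congruences, and let $N(b)$ be the number of those satisfying the first one. In the sequel, $b$ runs over the classes modulo $L$ with $N(b)\neq0$, and $c$ runs over all classes modulo $m$.

We first count congruent pairs. For each $b$, hypothesis (1) gives
\begin{align*}
\sum_{m\in\cM}\sum_cN_m(b,c)^2&=\sum_{\substack{i,i'\in I\\ y_i\equiv y_{i'}\equiv b\ (L)}}\big|\{m\in\cM:\ m\mid y_i-y_{i'}\}\big|\\
&\leq N(b)\big(\Lambda|\cM|+\Delta N(b)\big).
\end{align*}
Hence, by hypothesis (2),
\begin{equation}\label{eq:pairs}
\sum_{m\in\cM}\sum_{b,c}\frac{N_m(b,c)^2}{N(b)}\leq\Lambda L|\cM|+\Delta|I|\leq(1+\Delta)Y.
\end{equation}

Next we bound a moment of $\Phi_m$. Suppose that
\[
\bar s_1+\dots+\bar s_j\equiv\bar s_{j+1}+\dots+\bar s_{2j}\pmod m.
\]
The difference of the two sides of \eqref{eq:reciprocals}, multiplied by $s_1\cdots s_{2j}$, is then a multiple of $m$ of absolute value at most $2jS^{2j-1}<m$. So \eqref{eq:reciprocals} holds. There are $|\cS|$ non-empty partial sums in the definition of $\Phi_m(b,c)$. Applying the orthogonality of the characters modulo $m$ to the $2j$-th power of the modulus of each of them, we get
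\[
\sum_c\Phi_m(b,c)^{2j}\leq m\,|\cS|\,E_j(\cS),
\]
and thus
\begin{equation}\label{eq:moment}
\sum_{m\in\cM}\sum_{b,c}\frac{N(b)}{m^2}\,\Phi_m(b,c)^{2j}\leq VY\,|\cS|\,E_j(\cS).
\end{equation}

By the Cauchy--Schwarz inequality, \eqref{eq:pairs} and \eqref{eq:moment} imply
\[
\sum_{m\in\cM}\sum_{b,c}\frac{N_m(b,c)}{m}\,\Phi_m(b,c)^j\leq VY\left(\frac{(1+\Delta)\,|\cS|\,E_j(\cS)}{V}\right)^{\frac12}.
\]
The weights $N_m(b,c)/m$ have total mass at most $VY$, and H\"older's inequality gives the result.
\end{proof}

We will need two bounds for $E_j(\cS)$. They are known (see \cite{Karatsuba} and \cite{BG}), and we recall their short proofs.

\begin{Lem}\label{Lem:energy}
Let $j\geq1$.
\begin{enumerate}
\item If $B$ is a set of at most $K$ primes, all larger than $j$, then $E_j(B)^{1/(2j)}\leq\sqrt{jK}$.
\item If $B_1$ and $B_2$ are disjoint sets of at most $K_1$ and $K_2$ primes, and if $B_1B_2=\{r_1r_2:\ r_1\in B_1,\ r_2\in B_2\}$, then $E_j(B_1B_2)^{1/(2j)}\leq j^2\sqrt{K_1K_2}$.
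\end{enumerate}
\end{Lem}

\begin{proof}
(1) Consider a solution of \eqref{eq:reciprocals} and a prime $r\in B$. Taking $r$-adic valuations, we see that the numbers of occurrences of $r$ on the two sides are congruent modulo $r$. Since $r>j$, they are equal. Hence $E_j(B)\leq j!\,K^j\leq(jK)^j$.

(2) Taking valuations again, we see that no prime can divide exactly one of the terms $s_1,\dots,s_{2j}$ of a solution. So at most $j$ distinct primes of $B_1$ occur, and the sequence of the $2j$ factors from $B_1$ can be chosen in at most $K_1^jj^{2j}$ ways. The same is true for $B_2$, whence $E_j(B_1B_2)\leq j^{4j}(K_1K_2)^j$.
\end{proof}

\section{The sums $W(n)$ and blocks of primes}\label{sec:blocks}

The irreducibility of $f$ provides hypothesis (1) of Lemma~\ref{Lem:key} through the following observation.

\begin{Lem}\label{Lem:resultant}
Let $u\neq u'$ be positive integers not exceeding $X$, let $a,a'$ be integers with $0\leq a<u$ and $0\leq a'<u'$, and put
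\[
G(T)=(u'-u)\,g(T)-(u'a-ua').
\]
For $M\geq2$, the number of primes $m>M$ such that $f$ and $G$ have a common root modulo $m$ is $O(\log X/\log M)$.
\end{Lem}

\begin{proof}
We have $1\leq\deg G\leq d-1$. Since $f$ is irreducible of degree $d$, the resultant of $f$ and $G$ is a non-zero integer. It is $O(X^{2d})$, because the coefficients of $G$ are bounded by $X^2$. Finally it lies in the ideal of $\ZZ[T]$ generated by $f$ and $G$, so it is divisible by each of the primes under consideration.
\end{proof}

We can now prove the estimate on which all our theorems rest.

\begin{Prop}\label{Prop:trilinear}
Let $\cS$ be either a set $B$ of primes, or the product $B_1B_2$ of two disjoint sets of primes. Assume that the product $L$ of all these primes is at most $X^{1/10}$, and let $S=\max\cS$. Let $j\geq1$ and $M\geq2jS^{2j-1}$. Let $\cM$ be a set of primes in $(M,X^{1/4}]$, let $\cU$ be a set of positive integers not exceeding $X$, and let $V,Y>0$ satisfy
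\[
\sum_{m\in\cM}\frac1m\leq V,\qquad \sum_{u\in\cU}\rho(u)\leq Y,\qquad Y\geq X^{2/5}.
\]
Then, for all complex numbers $c_s$ with $|c_s|\leq1$, we have
\begin{multline*}
\sum_{m\in\cM}\frac1m\sum_{\substack{u\in\cU\\ (u,mL)=1}}\max_t\Bigg|\sum_{\substack{s\in\cS\\ s\leq t}}c_sW(smu)\Bigg|\\
\ll VY\left(1+\left(\frac{|\cS|\,E_j(\cS)\log X}{V\log M}\right)^{\frac1{2j}}\right),
\end{multline*}
where the implied constant depends only on $f$.
\end{Prop}

\begin{proof}
We treat the case $\cS=B_1B_2$; for $\cS=B$ one simply omits the set $B_2$. We may assume that $M<X^{1/4}$ and that the elements of $\cU$ are coprime to $L$.

For every prime $q$, number the elements of $Z(q)$ from $1$ to $\rho(q)$. Let $s=r_1r_2\in\cS$, $m\in\cM$ and $u\in\cU$ with $m\nmid u$. By the Chinese remainder theorem, a root modulo $smu$ is determined by a root $\mu\in Z(u)$ and by the numbers $i_0,i_1,i_2$ of its reductions modulo $m,r_1,r_2$. At the cost of a factor $d^3$, it is enough to bound the contribution of one triple $(i_0,i_1,i_2)$. We remove from $\cM$, $B_1$, $B_2$ the primes which have fewer than $i_0$, $i_1$, $i_2$ roots respectively. This does not increase $|\cS|$ or $E_j(\cS)$, and there is nothing to prove if one of the sets becomes empty. The three sets are disjoint, so there is an integer $\xi$ which is congruent to the selected root modulo each of the remaining primes.

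Let $I=\{(u,\mu):\ u\in\cU,\ \mu\in Z(u)\}$. For $i=(u,\mu)\in I$, define $a_i$ by
\[
a_i\equiv g(\mu)\pmod u,\qquad 0\leq a_i<u,
\]
and choose an integer $y_i$ such that
\begin{equation}\label{eq:def-y}
uy_i\equiv g(\xi)-a_i\pmod q
\end{equation}
for all the primes $q\in\cM\cup B_1\cup B_2$ which do not divide $u$.

Let $\nu$ be the root modulo $smu$ which is congruent to $\xi$ modulo $sm$ and to $\mu$ modulo $u$. Checking modulo $sm$ and modulo $u$, we find that $g(\nu)\equiv a_i+uy_i\pmod{smu}$. Therefore
\begin{equation}\label{eq:phase}
e\left(\frac{g(\nu)}{smu}\right)=e\left(\frac{y_i}{sm}\right)+O\left(\frac1m\right).
\end{equation}
We also have $\kappa(smu,\nu)=\kappa(s,\xi)\kappa(m,\xi)\kappa(u,\mu)$. Since $|\cS|\leq S<m$, the error terms in \eqref{eq:phase} contribute $O(VY)$. The main terms contribute at most
\begin{equation}\label{eq:reduced}
\sum_{m\in\cM}\frac1m\sum_{i\in I}\max_t\Bigg|\sum_{\substack{s\in\cS\\ s\leq t}}c_s\,\kappa(s,\xi)\,e\left(\frac{y_i}{sm}\right)\Bigg|,
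\end{equation}
where the condition $m\nmid u$ has been dropped by positivity.

It remains to check the hypotheses of Lemma~\ref{Lem:key}. Let $i=(u,\mu)$ and $i'=(u',\mu')$ with $u\neq u'$. Suppose that $m\in\cM$ divides $y_i-y_{i'}$ and does not divide $uu'$. By \eqref{eq:def-y},
\[
u'\big(g(\xi)-a_i\big)\equiv u\big(g(\xi)-a_{i'}\big)\pmod m.
\]
So $\xi$ is a common root modulo $m$ of $f$ and of the polynomial $G$ of Lemma~\ref{Lem:resultant}, with $a=a_i$ and $a'=a_{i'}$. Taking also into account the prime factors of $uu'$, we see that $y_i-y_{i'}$ is divisible by $O(\log X/\log M)$ primes of $\cM$. Thus hypothesis (1) holds with
\[
\Delta\ll\frac{\log X}{\log M},\qquad \Lambda=\max_{u\leq X}\rho(u)\leq X^{1/20}.
\]
Moreover $|I|\leq Y$ and $\Lambda L|\cM|\leq X^{1/20+1/10+1/4}=X^{2/5}\leq Y$. Lemma~\ref{Lem:key} now gives the required bound for \eqref{eq:reduced}.
\end{proof}

In order to apply the proposition, we cut the small primes into sets with a small product. {\bf For the rest of the paper, $J=\lceil\log_2X\rceil$ and $z$ is the least power of $2$ with $z\geq(\log X)^{d^2+3}$.} The letters $R$, $R_1$, $R_2$ denote powers of $2$ which are at least $z$. We put
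\[
M_R=(2R)^{5J},\qquad K_R=\left\lfloor\frac{\log X}{20\log 2R}\right\rfloor.
\]
Note that $M_R$ is a power of $2$ and that $M_R\leq r^{10J}$ for $r\in(R,2R]$.

Whenever $2R\leq X^{1/20}$, we split the primes of $(R,2R]$ into sets of consecutive primes, called \emph{blocks}. Each block has $K_R$ elements, except the last one which may have fewer. The product of the primes of a block is at most $X^{1/20}$. Since $R\geq z$, Chebyshev's estimate shows that
\begin{equation}\label{eq:blocks}
K_R\asymp\frac{\log X}{\log R},\qquad \big|\{\text{blocks in }(R,2R]\}\big|\ll\frac{R}{K_R\log R}.
\end{equation}
If $M_R<X^{1/4}$, then $2R<X^{1/(20J)}$, so that the blocks of $(R,2R]$ and of all the earlier intervals are defined.

\begin{Cor}\label{Cor:blocks}
Let $M_R\leq M<X^{1/4}$ and let $\cU$ and $Y$ be as in Proposition~\ref{Prop:trilinear}. For a set $\cS$ as below, let $L$ be the least common multiple of its elements and put
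\[
\Sigma(\cS)=\sum_{\substack{M<m\leq2M\\ m\leq X^{1/4}}}\ \sum_{\substack{u\in\cU\\ (u,mL)=1}}\max_t\Bigg|\sum_{\substack{s\in\cS\\ s\leq t}}W(smu)\Bigg|.
\]
\begin{enumerate}
\item If $B\subset(R,2R]$ is a block, then
\[
\Sigma(B)\ll\frac{MY}{\log M}\sqrt{JK_R}.
\]
\item If $B_1\subset(R_1,2R_1]$ and $B_2\subset(R,2R]$ are distinct blocks with $R_1\leq R$, then
\[
\Sigma(B_1B_2)\ll\frac{MY}{\log M}\,J^2\sqrt{K_{R_1}K_R}.
\]
\end{enumerate}
\end{Cor}

\begin{proof}
In both cases we have $L\leq X^{1/10}$ and $S\leq(2R)^2$, so that $2JS^{2J-1}\leq M_R\leq M$. We apply Proposition~\ref{Prop:trilinear} with $j=J$ and $V=C/\log M$, where $C\geq1$ is a suitable absolute constant. As $|\cS|\leq(\log X)^2$, we have
\[
\left(\frac{|\cS|\log X}{V\log M}\right)^{\frac1{2J}}\leq(\log X)^{\frac3{2J}}\leq e^{3/2}.
\]
Removing the weight $1/m$ costs a factor $2M$, and we conclude with Lemma~\ref{Lem:energy}.
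\end{proof}

\section{Almost prime moduli and proof of Theorem \ref{Thm:almost-primes}}\label{sec:almost-primes}

\noindent
{\bf Proof of Theorem \ref{Thm:weyl}\,(i).}
Write $n\in\cN_k$ as $n=p_1\cdots p_k$ with $p_1<\dots<p_k$. We say that $n$ is \emph{regular} if there is a power of two $R\geq z$ such that
\[
R<p_1\leq2R\qquad\text{and}\qquad M_R<p_2\leq X^{1/4}.
\]

We begin with the integers $n\leq X$ which are not regular. They satisfy at least one of the conditions
\begin{equation}\label{eq:irregular}
p_1\leq z,\qquad p_1<p_2\leq p_1^{10J},\qquad X^{1/4}<p_2\leq X.
\end{equation}
By Mertens' formula, the sum of $1/p_1$ under the first condition is $O(\log_3X)$. For fixed $p_1$, the same bound holds for the sum of $1/p_2$ under either of the other two. Since $p_1\cdots p_{k-1}\leq X^{1-1/k}$, the number of possible values of $p_k$ is $O(X/(p_1\cdots p_{k-1}\log X))$. Now $k\geq3$, so \eqref{eq:irregular} only involves $p_1,\dots,p_{k-1}$. Using $|W(n)|\leq d^k$, we find that these integers contribute
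\begin{equation}\label{eq:irregular-bound}
\ll\frac{X}{\log X}\sum_{\substack{p_1<\dots<p_{k-1}\leq X\\ \text{one of }\eqref{eq:irregular}\text{ holds}}}\frac1{p_1\cdots p_{k-1}}\ll\frac{XJ^{k-2}\log_3X}{\log X}.
\end{equation}

Now write a regular integer as $n=rmu$, with $r=p_1$, $m=p_2$ and $u\in\cN_{k-2}$. Let $B\subset(R,2R]$ be the block containing $r$. If we replace $r$ by any other prime of $B$, we obtain a regular integer with the same $B$, $m$ and $u$. Hence the regular integers $n\leq X$ are partitioned into families
\[
\{rmu:\ r\in B,\ r\leq X/(mu)\},
\]
in which $u$ is coprime to $m$ and to the primes of $B$. We group these families according to $B$ and to the power of two $M$ such that $M<m\leq2M$; it satisfies $M_R\leq M<X^{1/4}$. Then $u$ belongs to
\[
\cU=\{u\in\cN_{k-2}:\ u\leq X/(RM)\}.
\]
We have $X/(RM)\geq X^{1/2}$. Summing first over the largest prime factor of $u$, as above, we see that we can take
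\[
Y\asymp\frac{XJ^{k-3}}{RM\log X}.
\]
By Corollary~\ref{Cor:blocks}\,(1), the pair $(B,M)$ contributes
\[
\ll\frac{XJ^{k-3}}{R\log X\log M}\sqrt{JK_R}.
\]
The sum of $1/\log M$ over the powers of two $2\leq M\leq X$ is $O(J)$. We sum over $B$ by means of \eqref{eq:blocks}, and we recall that $\log R\leq(\log X)/(20J)$. The regular integers thus contribute
\begin{align*}
&\ll\frac{XJ^{k-2}}{\log X}\sum_R\frac1{\log R}\sqrt{\frac J{K_R}}\\
&\ll\frac{XJ^{k-2}}{\log X}\sqrt{\frac J{\log X}}\sum_R\frac1{\sqrt{\log R}}\ll\frac{XJ^{k-2}}{\log X}.
\end{align*}
Together with \eqref{eq:irregular-bound}, this proves (i).\hfill$\square$
\bigskip

To pass to the discrepancy, we use the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}. It states that, for every integer $H\geq1$, the discrepancy of $N$ points $\mathbf x_1,\dots,\mathbf x_N$ of $\TT^{d-1}$ is
\begin{equation}\label{eq:etk}
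\ll_d\frac1H+\sum_{\substack{\mathbf h\in\ZZ^{d-1}\\ 0<\|\mathbf h\|_\infty\leq H}}\frac1{\prod_i\max(1,|h_i|)}\,\Bigg|\frac1N\sum_{l\leq N}e(\mathbf h\cdot\mathbf x_l)\Bigg|.
\end{equation}
Note that $\mathbf h\cdot\mathbf v(n,\nu)=g(\nu)/n$.
\bigskip

\noindent
{\bf Proof of Theorem \ref{Thm:almost-primes}.}
We first bound the number of points from below. Consider the integers $n=p_1\cdots p_k\leq X$ with $p_1<\dots<p_{k-1}\leq X^{1/(3k)}$ and $p_k>X^{1/3}$. By \eqref{eq:pit} and the convergence of $\sum_p\rho(p)^2/p^2$, they give
\begin{equation}\label{eq:count}
\sum_{\substack{n\leq X\\ n\in\cN_k}}\rho(n)\gg\frac X{\log X}\sum_{p_1<\dots<p_{k-1}\leq X^{1/(3k)}}\ \prod_{i<k}\frac{\rho(p_i)}{p_i}\gg\frac{XJ^{k-1}}{\log X}.
\end{equation}
So, by Theorem~\ref{Thm:weyl}\,(i) with $\kappa=1$, each normalized Weyl sum in \eqref{eq:etk} is $O(\log_3X/J)$ as long as $H\leq X$. Taking $H=J$, we obtain
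\[
\cD(\cN_k,X)\ll\frac1J+\frac{(\log J)^{d-1}\log_3X}{J}\ll\frac{(\log_3X)^d}{\log_2X}.
\]
\hfill$\square$

\section{Unrestricted moduli and proof of Theorem \ref{Thm:all-moduli}}\label{sec:all-moduli}

We recall a standard estimate \cite[Theorem 01]{HT}. If $F$ is multiplicative and $0\leq F(p^\alpha)\leq A$ for all prime powers, then
\begin{equation}\label{eq:HT}
\sum_{u\leq N}F(u)\ll_A\frac N{\log N}\exp\Bigg(\sum_{p\leq N}\frac{F(p)}p\Bigg)\qquad(N\geq2).
\end{equation}
We will apply it to $\rho^2$ and, together with \eqref{eq:pit}, to the restriction of $\rho$ to the integers whose prime factors lie in a given set. Note that $\log z\ll J$.
\bigskip

\noindent
{\bf Proof of Theorem \ref{Thm:weyl}\,(ii).}
We first discard three sets of integers $n\leq X$, on which we use the bound $|W(n)|\leq\rho(n)$.

Let $\cE_1$ be the set of $n\leq X$ divisible by a product $pq$, where $p,q>z$ are equal or lie in the same block. A block has at most $\log X$ elements, and their ratios are at most $2$. Hence
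\[
|\cE_1|\leq2X\log X\sum_{p>z}\frac1{p^2}\ll\frac X{(\log X)^{d^2+2}}.
\]
By \eqref{eq:HT} we have $\sum_{n\leq X}\rho(n)^2\ll X(\log X)^{d^2}$. The Cauchy--Schwarz inequality then shows that $\cE_1$ contributes $O(X/\log X)$.

Let $\cE_2$ be the set of $n\leq X$, $n\notin\cE_1$, which have at most one prime factor in $(z,X^{1/4}]$. Such an $n$ is of the form $u$ or $ru$, where $r\leq X^{1/4}$ and $u$ has no prime factor in this interval. By \eqref{eq:HT}, the set $\cE_2$ contributes
\[
\ll\frac{X\log z}{\log X}\Bigg(1+\sum_{r\leq X^{1/4}}\frac1r\Bigg)\ll\frac{XJ^2}{\log X}.
\]

For any other $n\leq X$, let $r_1<r_2\leq X^{1/4}$ be the two smallest prime factors of $n$ exceeding $z$, and define $R_1\leq R_2$ by $R_i<r_i\leq2R_i$. Let $\cE_3$ be the set of those $n$ which have no prime factor in $(M_{R_2},X^{1/4}]$. If $n=r_1r_2u\in\cE_3$, the prime factors of $u$ lie in
\[
[2,z]\cup(r_2,r_2^{10J}]\cup(X^{1/4},X].
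\]
Since $X/(r_1r_2)\geq X^{1/2}$, it follows from \eqref{eq:HT} that $\cE_3$ contributes
\[
\ll\sum_{r_1<r_2\leq X^{1/4}}\frac{XJ\log z}{r_1r_2\log X}\ll\frac{XJ^4}{\log X}.
\]

We now turn to the remaining integers $n\leq X$. For them we have $M_{R_2}<X^{1/4}$, so $r_1$ and $r_2$ belong to blocks $B_1$ and $B_2$. These blocks are distinct because $n\notin\cE_1$. Let $m\leq X^{1/4}$ be the least prime factor of $n$ exceeding $M_{R_2}$, and write $n=r_1r_2mu$. Using again that $n\notin\cE_1$, we see that $u$ has no prime factor in
\[
(z,\max B_2]\cup(M_{R_2},m].
\]
Replace $r_1$ and $r_2$ by any primes of $B_1$ and $B_2$. If the resulting integer is at most $X$, then it lies outside $\cE_1\cup\cE_2\cup\cE_3$ and it has the same $B_1$, $B_2$, $m$ and $u$. The remaining integers are therefore partitioned into families
\[
\{smu:\ s\in B_1B_2,\ s\leq X/(mu)\}.
\]
We group them according to $B_1$, $B_2$ and the power of two $M$ such that $M<m\leq2M$; it satisfies $M_{R_2}\leq M<X^{1/4}$. Put $N=X/(R_1R_2M)\geq X^{1/2}$, and let $\cU$ be the set of $u\leq N$ with no prime factor in $(z,R_2]\cup(M_{R_2},M]$. By \eqref{eq:HT},
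\[
\sum_{u\in\cU}\rho(u)\ll\frac N{\log N}\cdot\log z\cdot\frac{\log M_{R_2}}{\log R_2}\cdot\frac{\log N}{\log M}\ll\frac{NJ^2}{\log M}.
\]
So we can take $Y\asymp NJ^2/\log M$ in Corollary~\ref{Cor:blocks}\,(2), and the triple $(B_1,B_2,M)$ contributes
\[
\ll\frac{XJ^4}{R_1R_2(\log M)^2}\sqrt{K_{R_1}K_{R_2}}.
\]
The sum of $(\log M)^{-2}$ over the powers of two $M\geq M_{R_2}$ is $O(1/(J\log R_2))$. Summing over the blocks by means of \eqref{eq:blocks}, we get a total of
\begin{align*}
&\ll XJ^3\sum_{R_1\leq R_2\leq X^{1/(20J)}}\frac1{(\log R_1)(\log R_2)^2\sqrt{K_{R_1}K_{R_2}}}\\
&\ll\frac{XJ^3}{\log X}\sum_{R_2\leq X}\frac1{(\log R_2)^{3/2}}\sum_{R_1\leq R_2}\frac1{(\log R_1)^{1/2}}\\
&\ll\frac{XJ^3}{\log X}\sum_{R_2\leq X}\frac1{\log R_2}\ll\frac{XJ^4}{\log X},
\end{align*}
which proves (ii).\hfill$\square$
\bigskip

\noindent
{\bf Proof of Theorem \ref{Thm:all-moduli}.}
The number of points is $\asymp X$. By Theorem~\ref{Thm:weyl}\,(ii) with $\kappa=1$ and by \eqref{eq:etk} with $H=\lceil\log X\rceil$, we have
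\[
\cD(\NN,X)\ll\frac1H+\frac{(\log H)^{d-1}J^4}{\log X}\ll\frac{(\log_2X)^{d+3}}{\log X}.
\]
\hfill$\square$

\section{Applications and examples}\label{sec:examples}

\subsection{Moduli with three large prime factors}
When $m$ runs over a long range, the parameter $V$ of Proposition~\ref{Prop:trilinear} is of order $1$ and a moment of bounded order is enough.
\bigskip

\noindent
{\bf Proof of Theorem \ref{Thm:large-factors}.}
The primes $r$ lie in intervals $(R,2R]$ with $X^{\eta/2}/2\leq R<X^\eta$. For $X$ large in terms of $\eta$, these values of $R$ satisfy
\[
R\geq z,\qquad 2R\leq X^{1/20},\qquad K_R\gg\frac1\eta,\qquad \sum_R\frac1{\log R}\ll1.
\]
Let $B\subset(R,2R]$ be a block and let $P$ be a power of two with $X^{1/2}/2\leq P<X$. We apply Proposition~\ref{Prop:trilinear} with
\[
\cS=B,\qquad j=2,\qquad M=X^{1/8},\qquad V=1,\qquad Y\asymp\frac P{\log X}.
\]
Here $\cM$ is the set of all primes in $(X^{1/8},X^{1/4}]$ and $\cU$ is the set of all primes in $(P,2P]\cap(X^{1/2},X]$. We take $c_r=R/r$ if $X^{\eta/2}<r\leq X^\eta$, and $c_r=0$ otherwise. The hypotheses hold, since $4(2R)^3\leq X^{1/8}$ and $\sum_{m\in\cM}1/m=\log2+o(1)$. By Lemma~\ref{Lem:energy} we have $|B|\,E_2(B)\leq4K_R^3$, so
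\[
\sum_{m\in\cM}\frac1m\sum_{p\in\cU}\Bigg|\sum_{r\in B}c_rW(rmp)\Bigg|\ll\frac{PK_R^{3/4}}{\log X}.
\]
We divide by $RP$ and sum over the $O(\log X)$ values of $P$ and over the blocks. By \eqref{eq:blocks}, the sum in the theorem is
\[
\ll\sum_R\frac{K_R^{-1/4}}{\log R}\ll\eta^{1/4}.
\]
\hfill$\square$
\bigskip

\noindent
{\bf Proof of Corollary \ref{Cor:large-factors}.}
There is a real trigonometric polynomial $Q$ on $\TT^{d-1}$ with positive mean value $Q_0$ such that $Q\leq0$ outside $\Omega$. Indeed, it suffices to approximate uniformly a non-zero continuous function $\phi\geq0$ supported in $\Omega$ and to subtract a small constant. Let $n=rmp$ run over the integers of Theorem~\ref{Thm:large-factors}. By \eqref{eq:pit}, we have $\sum_n\rho(n)/n=(\log2)^3+o(1)$ as $X\to\infty$. Applying the theorem with $\kappa=1$ to each non-zero frequency of $Q$, we get
\[
\sum_n\frac1n\sum_{\nu\in Z(n)}Q\big(\mathbf v(n,\nu)\big)=Q_0(\log2)^3+O_{f,Q}(\eta^{1/4})+o(1).
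\]
If $\eta$ is fixed and small enough, this is positive for all large $X$. Then one of the points $\mathbf v(n,\nu)$ lies in $\Omega$. Since $X^{1/2}<n\leq X^2$, the result follows with $c=\eta/4$.\hfill$\square$

\subsection{One root for each prime}
Let $\cP$ be a set of primes with $\gg t/\log t$ elements up to $t$, for all large $t$. Suppose that a root $\nu_p\in Z(p)$ is given for each $p\in\cP$; we make no assumption on the way it is chosen. For a squarefree integer $n$ with all its prime factors in $\cP$, let $\nu_n$ be the class modulo $n$ which is congruent to $\nu_p$ for every $p\mid n$.

\begin{Cor}\label{Cor:one-root}
Let $k\geq3$. The points $\mathbf v(n,\nu_n)$ are equidistributed in $\TT^{d-1}$ when $n$ runs over the products of $k$ distinct primes of $\cP$. The same is true when $n$ runs over all squarefree integers composed of primes of $\cP$.
\end{Cor}

\begin{proof}
For $p\in\cP$, let $\kappa_p$ be the characteristic function of $\{\nu_p\}$, and let all the other functions $\kappa_{p^\alpha}$ vanish. The sums in Theorem~\ref{Thm:weyl} are then the Weyl sums of the two families. By partial summation, $\sum_{p\leq t,\ p\in\cP}1/p\gg\log_2t$. Hence, as in \eqref{eq:count}, the first family has $\gg XJ^{k-1}/\log X$ members up to $X$, with a constant depending on $\cP$ and $k$. Taking $k=6$, we see that the second family has $\gg XJ^5/\log X$ members. In both cases we conclude by Weyl's criterion.
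\end{proof}

For example, let $f(T)=T^3-2$ and let $\cP$ be the set of primes $p\equiv2\pmod3$. If $n$ is a product of distinct primes of $\cP$, then $2$ has exactly one cube root $\nu_n$ modulo $n$, so no cancellation can occur within a single modulus. Nevertheless the points $(\nu_n/n,\nu_n^2/n)$ are equidistributed in $\TT^2$, already when $n$ is restricted to have three prime factors.

\begin{remark}
For $X/2<p\leq X$ take $\kappa_p(\nu)=e(-g(\nu)/p)$, and let all the other functions $\kappa_{p^\alpha}$ vanish. Then
\[
\sum_{n\leq X}W(n)=1+\sum_{X/2<p\leq X}\rho(p)\gg\frac X{\log X}.
\]
So the power of $\log X$ in Theorem~\ref{Thm:weyl}\,(ii) cannot be improved. The same example shows that no argument which is uniform in $\kappa$ can treat the case $k=1$. For $k=2$, our method stops because Proposition~\ref{Prop:trilinear} needs the three factors $s$, $m$ and $u$.
\end{remark}

\end{document}
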